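\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}

\title{Equivariant positivity for delta-matroids and Coxeter matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
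Every delta-matroid, realizable or not, has a class in the equivariant homology of $\OG(n,2n+1)$. We show that its Schubert coefficients are polynomials in the simple roots with non-negative coefficients. When the base polytope is full-dimensional, the class is bounded above, in the same sense, by the sum of Richardson classes which Chen and Lian found for the general torus orbit closure. We prove the corresponding statements for Coxeter matroids in every flag variety $G/P$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $T=(\bC^*)^n$ act on the orthogonal Grassmannian $\OG(n,2n+1)$, and let $Z_\Lambda$ be the orbit closure of a point $\Lambda$. For general $\Lambda$, Chen-Lian \cite{CL} degenerate $Z_\Lambda$ to a union of Richardson varieties $\Sigma_{I,I^c}$, and conclude that
\begin{equation}\label{eq:CL}
[Z_\Lambda]=\sum_{I\subset[n-1]}[\Sigma_{I,I^c}]
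\end{equation}
in $T$-equivariant homology.

A general point realizes the uniform delta-matroid. Equivariant localization attaches a class $[\cD]$ to every delta-matroid $\cD$, see \S\ref{sec:matroids}, and \cite{FS,ELS} for versions in $K$-theory. If $\cD$ is realized by $\Lambda$, then $[\cD]$ is a positive multiple of $[Z_\Lambda]$. If $\cD$ is not realizable, then there is no variety to degenerate, but one can still ask whether $[\cD]$ behaves like a piece of a degeneration of the general orbit closure.

Graham's theorem \cite{Graham} makes the question precise. It says that the class of a $T$-stable subvariety of a flag variety is a combination of classes of Schubert varieties with coefficients in $\bZ_{\ge0}[\alpha_1,\ldots,\alpha_r]$, where the $\alpha_i$ are the simple roots. Write $a\preceq b$ if $b-a$ has such an expansion. Our first result removes both generality and realizability from \eqref{eq:CL}.

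\begin{theorem}\label{thm:OG}
Let $\cD$ be any delta-matroid on $[n]$. Then $[\cD]\succeq0$. If the base polytope of $\cD$ has dimension $n$, then
\[
0\preceq[\cD]\preceq\sum_{I\subset[n-1]}[\Sigma_{I,I^c}],
\]
with equality on the right if and only if $\cD$ is uniform.
\end{theorem}

Delta-matroids are the Coxeter matroids of $\OG(n,2n+1)$. Given \eqref{eq:CL}, Theorem \ref{thm:OG} is therefore a case of the following statement, which has no restriction on the Lie type or the parabolic subgroup.

\begin{theorem}\label{thm:main}
Let $G$ be an adjoint semisimple complex group of rank $r$, let $P\subset G$ be parabolic, and let $M\subset W/W_P$ be a Coxeter matroid. Then $[M]\succeq0$ in $H_*^T(G/P)$. If the polytope of $M$ has dimension $r$, then $[M]\preceq[W/W_P]$, with equality if and only if $M=W/W_P$.
\end{theorem}

For ordinary matroids, non-negativity of the non-equivariant Schubert coefficients was conjectured by Berget-Fink \cite[Conjecture 9.13]{BF}, following Speyer \cite{Speyer}. It was proven by Larson-Stapledon \cite{LS} and extended to flag matroids by Li \cite{Li}. Both proofs rest on the Hodge theory of Larson-Partida \cite{LP}. That theory applies to delta-matroids having an enveloping matroid \cite{EFLS}, which not all do, and the resulting inequalities concern Schubert classes of type A. In another direction, Knutson--Sanchez--Sherman-Bennett \cite{KSSB} degenerate the general orbit closure in $G/B$ to unions of Richardson varieties, in all types.

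The point of Theorem \ref{thm:main} is that it controls every monomial of every equivariant coefficient of a non-realizable $M$. The proof works with the fixed-point data of varieties which need not exist. In \S\ref{sec:towers}, we write a Schubert coefficient as a sum over certain fixed points in a tower of $\bP^1$-bundles. In \S\ref{sec:morse}, we show how the Hodge-Riemann relations pass from one degree 1 class to all classes which increase along the fixed points. In \S\ref{sec:positivity}, we carry these relations through a quotient by $\bC^*$ and a projective bundle, where each monomial coefficient appears as a top Chern number. The upper bound is deduced in \S\ref{sec:upper}. The appendix proves two general facts on the Hodge-Riemann relations.

We do not obtain a combinatorial rule for the coefficients. We also do not decide whether $[M']\preceq[M]$ for every inclusion $M'\subset M$ of full-dimensional Coxeter matroids.

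\subsection{Conventions}
\begin{itemize}
\item Cohomology has real coefficients. Degrees are halved, so divisors have degree 1.
\item $R=H_T^*(\mathrm{pt})=\bR[\alpha_1,\ldots,\alpha_r]$ is the ring of polynomial functions on a real vector space $\mathfrak t$. The point $\one\in\mathfrak t$ has all $\alpha_i=1$, so $\hgt(\beta)=\beta(\one)$ is the height of a root.
\item $\Phi^+$ is the set of positive roots, and $N=|\Phi^+|$.
\item The restriction of an equivariant class $a$ to a fixed point $v$ is $a_v$. The product of the tangent weights at $v$ is $e_v$.
\item $\Res_z$ denotes the sum of the residues at all finite values of $z$.
\end{itemize}

\section{Preliminaries}

\subsection{Schubert classes}

Fix $T\subset B\subset P\subset G$. Let $w_0$ be the longest element of the Weyl group $W$. We regard classes on $G/B$ as functions $W\to R$. The class $\sigma_u$ of $\overline{B^-uB/B}$ is computed by the operators
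\[
(\partial_if)(w)=\frac{f(ws_i)-f(w)}{w\alpha_i}.
\]
Namely, $\partial_i\sigma_u$ equals $\sigma_{us_i}$ if $us_i<u$ and vanishes otherwise, and $\sigma_{w_0}$ is supported at $w_0$, with value $\prod_{\beta\in\Phi^+}\beta$. The $R$-algebra $H_T^*(G/B)$ is generated by the functions $w\mapsto w\chi$, for characters $\chi$ of $T$.

If $u$ is minimal in $uW_P$, then $\sigma_u$ is pulled back from $G/P$. These classes are dual to the classes of the Schubert varieties $X_u=\overline{BuP/P}$.

\subsection{Coxeter matroids and their classes}\label{sec:matroids}

A subset $M\subset W/W_P$ is a \emph{Coxeter matroid} if $w^{-1}M$ has a least element in Bruhat order for every $w\in W$, see \cite{BGW}. Write this element as $w^{-1}x(w)$, with $x(w)\in M$. The \emph{polytope} of $M$ is the convex hull of $M\lambda$, for a dominant weight $\lambda$ with stabilizer $W_P$. Its edges are parallel to roots.

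Let $X_W$ be the smooth projective $T$-toric variety of the fan of Weyl chambers. Label its fixed points by $W$ so that the tangent weights at $w$ are $-w\alpha_1,\ldots,-w\alpha_r$. A \emph{stratum} is a $T$-orbit closure in $X_W$.

\begin{definition}\label{def:class}
Let $X$ be a stratum whose cone spans the annihilator of the edge directions of the polytope of $M$. (So $X=X_W$ if the polytope has dimension $r$.) Define
\[
[M]=\sum_u\left(\sum_{v\in X^T}\frac{\sigma_u(x(v))}{e_v}\right)[X_u].
\]
\end{definition}

All choices of $X$ have the same fan, which refines the normal fan of the polytope, and they give the same class. If $M$ is realized by $p\in G/P$, then the orbit map extends to $X\to\overline{T\cdot p}$, sending $v$ to $x(v)$. Thus $[M]$ equals $[\overline{T\cdot p}]$ times the number of components of the stabilizer of $p$. For a general point of $\OG(n,2n+1)$, this number is 1.

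The preimage of $M$ in $W$ is a Coxeter matroid, whose function $x$ lifts that of $M$. From now on, we take $M\subset W$, and we fix a regular dominant character $\lambda$.

\begin{lemma}\label{lem:edge}
Let $w\in W$ and $\beta=-w\alpha_i$. Either $x(ws_i)=x(w)$, or $x(ws_i)=s_\beta x(w)$ and $x(w)^{-1}\beta<0$.
\end{lemma}

\begin{proof}
If $g\le g'$ in $W$, then $g\lambda-g'\lambda$ lies in the cone $C$ spanned by $\Phi^+$. Hence $x(w)\lambda-x(ws_i)\lambda$ lies in $wC\cap(-ws_iC)=\bR_{\le0}\beta$. The two weights have the same length, so they are equal or exchanged by $s_\beta$. In the second case, $\langle x(w)\lambda,\beta^\vee\rangle<0$.
\end{proof}

In particular, each character $\chi$ gives an equivariant line bundle $\mathcal L_\chi$ on $X_W$ with weights $x(w)\chi$. It follows that $f\circ x\in H_T^*(X_W)$ for all $f\in H_T^*(G/B)$. The main work is to prove:

\begin{theorem}\label{thm:strata}
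For every Coxeter matroid $M\subset W$, every stratum $X$ and every $u\in W$, the polynomial $c=\int_X\sigma_u\circ x$ lies in $\bZ_{\ge0}[\alpha_1,\ldots,\alpha_r]$.
\end{theorem}

Integrality follows from the localization formula and Gauss's lemma, so only the signs are in question.

\subsection{Polarizations}

A \emph{duality algebra} of dimension $d$ is a finite-dimensional commutative graded algebra $A$, with $A^0=\bR$, and a map $\int:A^d\to\bR$ inducing perfect pairings $A^p\times A^{d-p}\to\bR$. We extend $\int$ by zero to the other degrees. A class $\omega\in A^1$ \emph{polarizes} $A$ if, for all $p\le d/2$, the form $\int\omega^{d-2p}ab$ on $A^p$ is non-degenerate of signature
\[
\sum_{j\le p}(-1)^j(\dim A^j-\dim A^{j-1}).
\]
This is equivalent to the hard Lefschetz property together with the Hodge-Riemann relations. We also allow $A=0$, which is polarized by any class.

We use the Descent Lemma of Cattani-Kaplan-Schmid.

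\begin{theorem}[{\cite[Lemma 1.16]{CKS}, \cite[Theorem 3.2]{Cattani}}]\label{thm:descent}
Suppose that $\omega$ polarizes $A$, and that $f+s\omega$ polarizes $A$ for all $s>0$. Then $\omega$ polarizes $A/\ann(f)$, a duality algebra of dimension $d-1$ for the map $a\mapsto\int fa$.
\end{theorem}

A symmetric form on a filtered vector space $F_0\subset F_1\subset\cdots$ is a \emph{Hodge form} if, for all $p$, it is non-degenerate on $F_p$ and $(-1)^p$-definite on $F_p\cap F_{p-1}^\perp$. Tensor products of Hodge forms are Hodge forms. The next two statements are proven in the appendix.

\begin{lemma}\label{lem:hodge}
\begin{enumerate}
\item[(a)] For any real $a_1,\ldots,a_l$, the form $\Res_z\bigl(fg\,e^z/\prod_i(z-a_i)\bigr)$ on polynomials of degree less than $l$, filtered by degree, is a Hodge form.
\item[(b)] If $\omega$ polarizes $A$, then $\int ab\,e^\omega$ is a Hodge form for the filtration $A^{\le p}$.
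\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:convex}
Each connected component of the set of classes polarizing $A$ is an open convex cone.
\end{lemma}

\section{Towers of $\bP^1$-bundles}\label{sec:towers}

Fix $M,X,u$ and $c$ as in Theorem \ref{thm:strata}. We build a relative version of the Bott towers of Grossberg-Karshon \cite{GK}.

\subsection{The construction}

Suppose that $Y$ is a smooth projective $T$-variety with finitely many fixed points, a function $x:Y^T\to W$, and line bundles $\mathcal L_\chi$ with weights $x(v)\chi$. Let $Y'=\bP(\cO\oplus\mathcal L_{\alpha_i})$. Two fixed points lie over $v\in Y^T$, with vertical tangent weights $-x(v)\alpha_i$ and $x(v)\alpha_i$. Define $x$ to be $x(v)$ at the first and $x(v)s_i$ at the second. The vertical weight at any fixed point $v'$ is then $-x(v')\alpha_i$.

The points of the second kind lie on a section. Twisting the pullback of $\mathcal L_\chi$ by $-\langle\chi,\alpha_i^\vee\rangle$ times this section gives the bundle $\mathcal L_\chi$ on $Y'$. By localization, $f\circ x$ pushes forward to $(\partial_if)\circ x$.

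Start from $X$ and apply this construction along a reduced word for $u^{-1}w_0$. From now on, $Y$ denotes the result. All of its tangent weights are roots, and $c=\int_Y\sigma_{w_0}\circ x$ is homogeneous of degree $N-\dim Y$. For $a\in H_T^*(Y)$, put
\begin{equation}\label{eq:phi}
\phi(a)=\sum_{x(v)=w_0}\frac{a_v}{e_v}=\frac{\int_Ya\cdot(\sigma_{w_0}\circ x)}{\prod_{\beta\in\Phi^+}\beta}.
\end{equation}
Let $\psi\in H^1_T(Y)$ be the class with $\psi_v=w_0\lambda-x(v)\lambda$. Each $-\psi_v$ is a non-negative combination of simple roots, and it vanishes exactly when $x(v)=w_0$.

\subsection{Fixed loci of subtori}

For $\beta\in\Phi^+$, a \emph{$\beta$-cube} is a connected component of the fixed locus of $(\ker\beta)^\circ$ in $Y$.

\begin{lemma}\label{lem:cube}
Let $Z$ be a $\beta$-cube of dimension $k$.
\begin{enumerate}
\item[(a)] We have $H_T^*(Z)=R[z_1,\ldots,z_k]/(z_j^2-\beta^2)$. The fixed points of $Z$ correspond to the sign vectors $\epsilon\in\{\pm1\}^k$, by $z_j=\epsilon_j\beta$, and these are the tangent weights of $Z$.
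\item[(b)] Either $x$ is constant on $Z^T$, or it takes two values $w,s_\beta w$, and $x(v)^{-1}\beta<0$ exactly when $\epsilon_k(v)=1$. In the second case, $\psi|_Z-\kappa z_k\in R$ for some $\kappa>0$.
\end{enumerate}
Moreover, there is a rational ample class $L\in H_T^1(Y)$ such that, on every cube, $L|_Z-\sum_j\kappa_jz_j\in R$ with all $\kappa_j>0$.
\end{lemma}

\begin{proof}
We induct along the tower. In $X$, a cube is a point or a $\bP^1$, and (b) is Lemma \ref{lem:edge}. Consider a step $Y'\to Y$ and a $\beta$-cube $Z\subset Y$.

If $(\ker\beta)^\circ$ acts trivially on $\mathcal L_{\alpha_i}|_Z$, then $x\alpha_i=\pm\beta$ on $Z^T$, and the preimage of $Z$ is a cube. Let $z_{k+1}$ be the first Chern class of the vertical tangent bundle. Part (a) follows from Leray-Hirsch. Part (b) follows from $xs_i=s_\beta x$ and $-x\alpha_i=\epsilon_{k+1}\beta$.

Otherwise, the cubes over $Z$ are the two sections. On each, $x$ is multiplied on the right by $1$ or by $s_i$. Since $x\alpha_i\ne\pm\beta$, the sign of $x^{-1}\beta$ does not change.

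To obtain $L$, take an ample class on $X$, and at each step add a sufficiently small positive multiple of the vertical tangent class.
\end{proof}

\subsection{Triangular bases}

Let $\xi\in\mathfrak t$ lie on no root hyperplane. Let $e_v^-$ be the product of the tangent weights at $v$ which are negative at $\xi$, and let $\ind_\xi(v)$ be their number. Declare $v'<_\xi v$ if both lie in a $\beta$-cube, their sign vectors differ only in position $j$, and $\epsilon_j(v)\beta(\xi)>0$. By Lemma \ref{lem:cube}, the function $L_v(\xi)$ strictly increases along these relations, so they generate a partial order. The function $\psi_v(\xi)$ is weakly increasing.

\begin{proposition}\label{prop:thom}
There is an $R$-basis $\{\theta^\xi_v\}$ of $H_T^*(Y)$ such that $\theta^\xi_v$ has degree $\ind_\xi(v)$, is supported on $\{v'\le_\xi v\}$, and equals $e_v^-$ at $v$.
\end{proposition}

\begin{proof}
The argument is a dimension count in the style of Guillemin-Zara \cite{GZ}. Suppose that a class $a$ vanishes at all $v'>_\xi v$. Let $Z$ be the $\beta$-cube through $v$. Changing the signs of $\beta$ and $\epsilon$ if necessary, assume $\beta(\xi)>0$. On $Z$, the class $a\prod_{\epsilon_j(v)=1}(z_j+\beta)$ is supported at $v$. Its integral is a polynomial, so $a_v$ is divisible by $\beta^i$, where $i$ is the number of $j$ with $\epsilon_j(v)=-1$. Varying $\beta$, we find that $e_v^-$ divides $a_v$.

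Now choose a linear extension of $<_\xi$, and filter $H_T^*(Y)$ by supports. The graded piece at $v$ embeds in $e_v^-R$. By the Bia\l ynicki-Birula decomposition, $H_T^*(Y)$ and $\bigoplus_ve_v^-R$ have the same Hilbert series, so all of these embeddings are onto. Taking a linear extension which begins with $\{v'\le_\xi v\}$ produces $\theta^\xi_v$. These classes generate the graded pieces for any linear extension, so they form a basis.
\end{proof}

\section{Morse systems}\label{sec:morse}

\subsection{Definitions}

The following definition imitates the localized equivariant cohomology of a variety with a $\bC^*$-action. The algebras $A_v$ stand for the cohomology rings of the fixed components. We write $a^j$ for the degree $j$ part of $a\in A_v$ when $j=0,1$.

\begin{definition}\label{def:morse}
A \emph{Morse system} $\cM$ consists of:
\begin{enumerate}
\item[(i)] a finite poset $V$;
\item[(ii)] for each $v\in V$, a non-zero duality algebra $A_v$ of dimension $d_v$, a non-empty open convex cone $K_v\subset A_v^1$ of polarizing classes, an integer $\ind(v)\ge0$, and an element $\nu_v\in A_v$ with $(-1)^{\ind(v)}\nu_v^0>0$;
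\item[(iii)] a filtration $\bR\cdot1=F_0\subset F_1\subset\cdots$ of $\cH=\prod_vA_v$, with $F_pF_q\subset F_{p+q}$ and $F_1\subset\prod_vA_v^{\le1}$.
\end{enumerate}
We require elements $\theta_{v,b}\in\cH$, where $b$ runs over a homogeneous basis of $A_v$, with the following properties. The element $\theta_{v,b}$ is supported on $\{v'\le v\}$. Its component at $v$ is $b$ plus terms of higher degree. The space $F_p$ is spanned by the $\theta_{v,b}$ with $\ind(v)+\deg b\le p$.
\end{definition}

Put $\int_\cM a=\sum_v\int_{A_v}\nu_va_v$. This gives a perfect pairing on $\cH$. For $D\ge0$, let $B_D=B_D(\cM)$ be the quotient of the graded algebra $\bigoplus_pF_p$ by the radical of the pairings $F_p\times F_{D-p}\to\bR$. It is a duality algebra of dimension $D$. Write $y$ for the element $1\in F_1$. Then $B_D/\ann(y)=B_{D-1}$. For large $D$, we have $B_D^p=F_p$ for all $p\le D/2$.

\begin{definition}
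A class $\mu\in F_1$ is \emph{ample} if $v\mapsto\mu_v^0$ is positive and strictly increasing, and $\mu^1_v\in K_v$ for all $v$. It is \emph{nef} if $v\mapsto\mu_v^0$ is non-negative and weakly increasing, and $\mu_v^1\in\overline{K_v}$ for all $v$. The system is \emph{polarized} if ample classes exist, and each of them polarizes $B_D$ for every $D\ge0$.
\end{definition}

\subsection{A criterion for polarization}

\begin{lemma}\label{lem:large}
Given a compact set of ample classes, all of them polarize $B_D$ for all sufficiently large $D$.
\end{lemma}

\begin{proof}
We need the signature of $\int_\cM\mu^mab$ on $F_p$, where $m=D-2p$. Since $\mu$ is the square of a unit of $\cH$, this signature does not depend on $m$ when $F_p=\cH$. So only finitely many $p$ matter, and we may fix one.

Multiply $\theta_{v,b}$ by $(\mu_v^0)^{-m/2}m^{\deg b-d_v/2}$, and consider the Gram matrix of the resulting basis. An element $v''$ contributes to the entry of $\theta_{v,b}$ and $\theta_{v',b'}$ only if $v''\le v,v'$. Its contribution is bounded by a polynomial in $m$ times
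\begin{equation}\label{eq:ratio}
(\mu_{v''}^0)^m/(\mu_v^0\mu_{v'}^0)^{m/2}.
\end{equation}
It tends to zero unless $v=v'=v''$. In that case, the binomial theorem gives the limit
\[
\nu_v^0\int_{A_v}bb'\exp(\mu_v^1/\mu_v^0).
\]
The convergence is uniform in $\mu$. By Lemma \ref{lem:hodge}(b), the limit matrix is non-degenerate. Its signature is the sum of $(-1)^{\ind(v)+\deg b}$ over the basis of $F_p$, as required.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $\omega$ be ample. Suppose that, for all large $D$, the class $y$ lies in the closure of the component of polarizing classes of $B_D$ containing $\omega$. Then $\cM$ is polarized.
\end{proposition}

The hypothesis holds, for example, if $\omega+sy$ polarizes $B_D$ for all $s\ge0$ and all large $D$.

\begin{proof}
Let $\mu$ be ample. By Lemma \ref{lem:large}, the segment from $\omega$ to $\mu$ consists of polarizing classes of $B_D$ when $D$ is large. By Lemma \ref{lem:convex}, all $\mu+sy$ with $s\ge0$ polarize $B_D$. By Theorem \ref{thm:descent}, they all polarize $B_D/\ann(y)=B_{D-1}$, and so on down to $B_0$.
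\end{proof}

\subsection{Restriction to the top level}

If $V'\subset V$ is upward closed, then projection to $\prod_{v\in V'}A_v$ gives a Morse system $\cM|_{V'}$.

\begin{proposition}\label{prop:face}
Let $\cM$ be polarized, let $f$ be nef, and let $V'$ be the set where $f_v^0$ is largest. If $f_v^1=0$ for all $v\in V'$, then $\cM|_{V'}$ is polarized.
\end{proposition}

\begin{proof}
Assume $V'\ne V$, and subtract a constant from $f$ so that $\min f_v^0=0$. For $\mu$ ample and $s>0$, the class $f+s\mu$ is ample. By repeated use of Theorem \ref{thm:descent}, every ample class polarizes $B_{D+k}/\ann(f^k)$, for all $D$ and $k$.

Take $k>\max d_v$. Then $f^k$ vanishes at every $v$ with $f_v^0=0$. Hence this quotient is $B_D(\cM')$, where $\cM'$ is the restriction of $\cM$ to $\{f_v^0>0\}$ with each $\nu_v$ replaced by $\nu_vf_v^k$. By Proposition \ref{prop:criterion}, the system $\cM'$ is polarized.

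Repeat until only $V'$ remains. On $V'$, the $\nu_v$ have been multiplied by a common positive constant.
\end{proof}

\section{Positivity}\label{sec:positivity}

\subsection{Overview}

For motivation, suppose that $x$ came from an equivariant morphism $Y\to G/B$. Then $c$ would be the multidegree of the part of $Y$ over the open cell $\bC^N$ around $w_0$. The quotient of that part by the cocharacter $\one$ would map to a weighted projective space, and from there to $\bP^{N-1}$. After twisting over a product of projective spaces, a coefficient of $c$ would become a top Chern number of the universal quotient bundle. This is non-negative by Bloch-Gieseker \cite{BG}.

We carry out each step with Morse systems. Theorem \ref{thm:strata} is immediate if $\dim Y=0$ or $N=1$. We may thus assume that $\dim Y\ge1$, that $l:=N-1\ge1$, and that $c\ne0$. In particular, $x$ takes the value $w_0$.

\subsection{The fixed points over $w_0$}\label{sec:top}

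Let $S'$ be a product of projective spaces, with integral nef classes $h'_1,\ldots,h'_r$. Form the graded algebra
\[
H_T^*(Y)\otimes_RH^*(S')[t],\qquad\alpha_i\mapsto t-h_i'.
\]
Setting $t=1$ and restricting to fixed points maps it to $\prod_{v\in Y^T}H^*(S')$. Let $F_p$ be the image of the degree $p$ part. Use the order $<_\one$, the index $\ind_\one$, the ample cone of $S'$, and $\nu_v=1/e_v$. By Proposition \ref{prop:thom}, this is a Morse system $\cM_1$, in which $t$ plays the role of $y$. Let $\cM_1^{\mathrm{top}}$ be its restriction to $\{v:x(v)=w_0\}$, which is the set where $\psi_v(\one)$ is largest.

\begin{proposition}\label{prop:top}
The system $\cM_1^{\mathrm{top}}$ is polarized.
\end{proposition}

\begin{proof}
Let $t$ be the hyperplane class of $\bP^j$. Let $\cY\to S'\times\bP^j$ be the $Y$-bundle associated to the $T$-bundle with characteristic classes $\alpha_i=t-h'_i$. By Leray-Hirsch and the localization formula, $H^*(\cY)=B_D(\cM_1)$ for $D=\dim\cY$.

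Let $h$ be ample on $S'$, and put $\omega=L+C(t+h)$. A multiple of $L$ embeds $Y$ equivariantly in a projective space. So $\cY$ lies in the projectivization of a sum of line bundles, whose classes are linear combinations of the $t-h_i'$ not depending on $j$. Hence, for $C$ large independently of $j$, the classes $\omega+st$ with $s\ge0$ are ample on $\cY$. They are also ample in $\cM_1$. The classical Hodge-Riemann relations and Proposition \ref{prop:criterion} show that $\cM_1$ is polarized.

Write $\psi_v=-\sum k_i\alpha_i$, with $k_i\ge0$. Then $\psi^1_v=\sum k_ih_i'$ is nef, and it vanishes when $x(v)=w_0$. Proposition \ref{prop:face} therefore applies to $f=\psi+Ct$, for $C$ large.
\end{proof}

\subsection{The quotient}

Fix a monomial $\alpha_1^{m_1}\cdots\alpha_r^{m_r}$ of degree $\deg c$. Let $S=\prod_i\bP^{m_i}$, with hyperplane classes $h_i$. Note that $\dim S+\dim Y-1=l$.

Choose $\eta\in\mathfrak t$ with positive integer coordinates $\eta_i$, such that the numbers $\beta(\eta)/\hgt(\beta)$ are distinct. Order $\Phi^+$ by these numbers. Define
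\[
E=H_T^*(Y)\otimes_RH^*(S)[\tau,y],\qquad\alpha_i\mapsto\tau+\eta_iy+h_i.
\]
A positive root $\beta$ maps to $\hgt(\beta)(\tau+q_\beta)$, where $q_\beta$ is a convex combination of the $\eta_iy+h_i$. The point $\xi_\beta=\eta-\frac{\beta(\eta)}{\hgt(\beta)}\one$ lies on the hyperplane $\beta=0$. For $\gamma\in\Phi^+$, the number $\gamma(\xi_\beta)$ is positive if $\gamma>\beta$ and negative if $\gamma<\beta$.

Let $V$ be the set of cubes on which $x$ is non-constant and takes the value $w_0$. By Lemma \ref{lem:cube}(b), it takes this value exactly where $\epsilon_k=1$. For a $\beta$-cube $Z\in V$ of dimension $k$, put
\[
A_Z=H^*(S)[z_1,\ldots,z_{k-1}]/(z_j^2)=H^*(S\times(\bP^1)^{k-1}),
\]
and let $K_Z$ be the ample cone. Map $E\to A_Z$ by restricting to $Z$ and setting $y=1$, $\tau=-q_\beta$ and $z_k=0$. Let $F_p$ be the image of $E^p$ in $\cH=\prod_ZA_Z$.

Let $\ind(Z)$ be the number of normal weights of $Z$ which are negative at $\xi_\beta$. Let $e(N_Z)$ be the Euler class of the normal bundle, and put
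\[
\nu_Z=\frac{2^{k-1}}{\hgt(\beta)\,e(N_Z)}\in A_Z.
\]
Finally, declare $Z'<Z$ if the pair $(\tau^0_{Z'},L^0_{Z'})$ is lexicographically smaller than $(\tau^0_Z,L^0_Z)$. In particular, if a $\gamma$-cube lies below a $\beta$-cube, then $\gamma\ge\beta$.

\begin{lemma}\label{lem:quotient}
These data form a Morse system $\cM_2$, and for $a\in E$,
\begin{equation}\label{eq:residue}
\int_{\cM_2}a=\int_S\Res_\tau\phi(a)\Big|_{y=1}.
\end{equation}
\end{lemma}

Formula \eqref{eq:residue} is a formal version of Kalkman's residue formula for symplectic quotients \cite{Kalkman}.

\begin{proof}
By \eqref{eq:phi}, the function $\phi(a)$ has at most simple poles, at $\tau=-q_\beta$. To find the residue there, group the fixed points into $\beta$-cubes. A cube on which $x$ is constant contributes no pole along $\beta=0$. A $\beta$-cube $Z\in V$ contributes
\[
\int_Z\frac{a\,(z_k+\beta)}{2\beta\,e(N_Z)}.
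\]
Since $\int_Z$ is $2^k$ times the coefficient of $z_1\cdots z_k$, the residue is $\int_{A_Z}\nu_Za$ after integrating over $S$. This proves \eqref{eq:residue}. Since $\phi(1)$ is non-zero of negative degree, it has a pole, so $V\ne\emptyset$.

Next, we construct the triangular elements. Let $Z\in V$ be a $\beta$-cube, and let $J\subset\{1,\ldots,k-1\}$. Let $v\in Z^T$ have $\epsilon_j=-1$ exactly for $j\in J$, so that $x(v)=w_0$. Take $\xi=\xi_\beta+\varepsilon\one$ with $\varepsilon>0$ small, and let $\theta=\theta^\xi_v$. Its degree is $\ind(Z)+|J|$.

The function $L(\xi_\beta)$ is constant on $\beta$-cubes, and strictly increases along the generating relations of $<_\xi$ for all other roots. Thus $\theta$ vanishes on every $\beta$-cube $Z'\ne Z$ with $L^0_{Z'}\ge L_Z^0$. On $Z$ itself, it vanishes wherever $\epsilon_j=1$ for some $j\in J$. So $\theta|_Z=a\prod_{j\in J}(z_j-\beta)$, and $a_v(\xi_\beta)\ne0$ because $\theta_v=e_v^-$. The image of $\theta$ in $A_Z$ is therefore a unit times $\prod_{j\in J}z_j$.

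Let $Z'\in V$ be a $\gamma$-cube of dimension $k'$, with $\gamma<\beta$. At the points of $Z'$ with $\epsilon_{k'}=-1$, the class $\psi$ is a negative multiple of $\gamma$, so $\psi(\xi)>0=\psi_v(\xi)$. Hence $\theta$ vanishes at these points. Then $\theta|_{Z'}$ is divisible by $z_{k'}+\gamma$, and maps to zero in $A_{Z'}$.

Multiplying the classes $\theta$ by monomials in the $h_i$ and rescaling gives elements $\theta_{Z,b}\in F_{\ind(Z)+\deg b}$, with the supports and leading terms of Definition \ref{def:morse}. In particular,
\begin{equation}\label{eq:count}
\dim F_p\ge\#\{(Z,b):\ind(Z)+\deg b\le p\}.
\end{equation}

It remains to prove equality. The same construction with $\xi=-\xi_\beta+\varepsilon\one$ gives elements which are triangular for the opposite order. Here $\ind(Z)$ is replaced by the number of positive normal weights, which is $l-d_Z-\ind(Z)$. By Poincar\'e duality for $A_Z$, we get
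\[
\dim F_{l-1-p}\ge\#\{(Z,b):\ind(Z)+\deg b>p\}.
\]
By \eqref{eq:residue}, the map $\int_{\cM_2}$ vanishes on $F_{l-1}$ for degree reasons. So $F_p$ and $F_{l-1-p}$ are orthogonal, and their dimensions sum to at most $\dim\cH$. Equality holds in \eqref{eq:count}.
\end{proof}

\begin{proposition}\label{prop:quotient}
The system $\cM_2$ is polarized.
\end{proposition}

\begin{proof}
Let $D>l$, and let $y$ be the hyperplane class of $\bP^{D-l}$. Apply \S\ref{sec:top} with
\[
S'=S\times\bP^{D-l},\qquad g=\sum_i(\eta_iy+h_i),\qquad h'_i=g-\eta_iy-h_i,
\]
and put $t=\tau+g$. Then $t-h_i'=\tau+\eta_iy+h_i$. So $B_D(\cM_1^{\mathrm{top}})$ and $B_D(\cM_2)$ are both quotients of $E$.

Let $a\in E^D$. Its integral in $\cM_1^{\mathrm{top}}$ is obtained by expanding $\phi(a)$ in powers of $t^{-1}$, integrating over $S'$, and setting $t=1$. As $\phi(a)$ is homogeneous of degree $\dim S'-1$, only the coefficient of $t^{-1}$ contributes. That coefficient is $\Res_t\phi(a)=\Res_\tau\phi(a)$. By \eqref{eq:residue} and homogeneity, the two integrals agree on $E^D$. Hence $B_D(\cM_2)=B_D(\cM_1^{\mathrm{top}})$.

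Let $\omega=L+C(t+y+\sum h_i)$. On a $\beta$-cube, $t=g-q_\beta$ is a non-negative combination of $y$ and the $h_i$. By Lemma \ref{lem:cube}, the class $\omega$ is ample in $\cM_2$ for $C$ large. For $C$ large independently of $D$, the classes $\omega+sy$ with $s\ge0$ are also ample in $\cM_1^{\mathrm{top}}$. They polarize $B_D(\cM_2)$ by Proposition \ref{prop:top}. Now apply Proposition \ref{prop:criterion}.
\end{proof}

\subsection{The projective bundle}

We work in $\cH$, where $y=1$. Let $\Pi(\zeta)=\prod_{\beta\in\Phi^+}(\zeta-q_\beta)$, and put
\[
Q(\zeta)=\frac{\Pi(\zeta)-\Pi(-\tau)}{\zeta+\tau}.
\]
This polynomial is monic of degree $l$, and its coefficient of $\zeta^{l-j}$ lies in $F_j$. On a $\beta$-cube, it equals $\prod_{\gamma\ne\beta}(\zeta-q_\gamma)$. Define
\[
\cH'=\cH[\zeta]/(Q),\qquad F'_p=\bigoplus_{j<l}F_{p-j}\zeta^j,\qquad\int_{\cM_3}a=\int_{\cM_2}\Res_\zeta\frac{a}{Q(\zeta)}.
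\]
The algebra $\cH'$ is a product of copies of the $A_Z$, indexed by pairs $(Z,\gamma)$, where $Z\in V$ is a $\beta$-cube and $\gamma\ne\beta$. On this factor, $\zeta=q_\gamma$. Give the pairs the product order, keep the cones $K_Z$, and put
\[
\ind(Z,\gamma)=\ind(Z)+\#\{\gamma'>\gamma:\gamma'\ne\beta\},\qquad
\nu_{(Z,\gamma)}=\nu_Z\prod_{\gamma'\ne\beta,\gamma}(q_\gamma-q_{\gamma'})^{-1}.
\]

\begin{lemma}\label{lem:bundle}
These data form a Morse system $\cM_3$. If $\omega$ is ample in $\cM_2$, then $\omega+\varepsilon\zeta$ is ample in $\cM_3$ for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
Let $\Pi_\gamma(\zeta)=\prod_{\gamma'>\gamma}(\zeta-q_{\gamma'})$. Up to a scalar, define $\theta_{(Z,\gamma),b}$ to be
\[
\theta_{Z,b}\,\Pi_\gamma(\zeta)\quad\text{if }\beta<\gamma,\qquad
\theta_{Z,b}\,\frac{\Pi_\gamma(\zeta)-\Pi_\gamma(-\tau)}{\zeta+\tau}\quad\text{if }\beta>\gamma.
\]
In the second case, $\theta_{Z,b}$ is supported on $\beta'$-cubes with $\beta'\ge\beta>\gamma$. On such a cube, the fraction is the product of the $\zeta-q_{\gamma'}$ with $\gamma'>\gamma$ and $\gamma'\ne\beta'$. So in both cases, the support, leading term and degree are as required. These elements span the $F'_p$ by a dimension count.

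The last statement holds because $q_\gamma^0$ is positive and strictly increasing in $\gamma$, and $q_\gamma^1$ is nef.
\end{proof}

\begin{proposition}\label{prop:bundle}
The system $\cM_3$ is polarized.
\end{proposition}

\begin{proof}
Fix $\omega$ ample in $\cM_2$. We claim that, for $D$ large, $\omega+\varepsilon\zeta$ polarizes $B_D(\cM_3)$ for all $0<\varepsilon\le1$.

If not, then as in Lemma \ref{lem:large}, the signature condition fails for a fixed $p$ along a sequence of pairs $(m,\varepsilon)$ with $m=D-2p\to\infty$. We may assume that $\varepsilon$ converges, and that $m\varepsilon\to\delta\in[0,\infty]$.

Suppose that $\delta=\infty$. Repeat the proof of Lemma \ref{lem:large} for $\cM_3$ and $\mu=\omega+\varepsilon\zeta$. If $v,v',v''$ do not all lie over the same $Z$, then \eqref{eq:ratio} still decays exponentially in $m$. If they do, then the components of the two basis elements at $v''$ are multiples of the components of $\theta_{Z,b}$ and $\theta_{Z,b'}$ at $Z$. These have no terms of degree below $\deg b$ and $\deg b'$, so the contribution is at most a constant times \eqref{eq:ratio}. As $m\varepsilon\to\infty$, it tends to zero unless $v=v'=v''$. The limit is as in Lemma \ref{lem:large}, a contradiction.

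Suppose that $\delta<\infty$. Put $z=m\varepsilon\zeta$, and use the basis $\theta_{Z,b}z^j$ of $F_p'$. Up to a positive factor, the form is
\[
\sum_Z\int_{A_Z}\nu_Z\Res_z\frac{aa'\,(\omega_Z+z/m)^m}{\prod_{\gamma\ne\beta}(z-m\varepsilon q_\gamma)}.
\]
Rescale the $\theta_{Z,b}$ as in Lemma \ref{lem:large} for $\cM_2$ and $\omega$. The Gram matrix converges to a block diagonal matrix, whose block at $Z$ has entries
\[
\nu_Z^0\cdot\int_{A_Z}bb'\exp(\omega^1_Z/\omega^0_Z)\cdot\Res_z\frac{z^{j+j'}\exp(z/\omega_Z^0)}{\prod_{\gamma\ne\beta}(z-\delta q^0_\gamma)}.
\]
By Lemma \ref{lem:hodge}, this is $\nu_Z^0$ times a tensor product of Hodge forms. So the limit is non-degenerate with the required signature, again a contradiction. The claim follows.

Now fix a large $D$. We have $B_D(\cM_3)=A[\zeta]/(Q)$, where $A=B_{D-l+1}(\cM_2)$. In terms of $z=\varepsilon\zeta$, the relation $Q=0$ tends to $z^l=0$ as $\varepsilon\to0$. By Proposition \ref{prop:quotient} and the K\"unneth property of polarizations, $\omega+sy+z$ polarizes $A\otimes\bR[z]/(z^l)$ for $s\ge0$. So, for any $s_0$ and all small $\varepsilon>0$, the classes $\omega+sy+\varepsilon\zeta$ with $0\le s\le s_0$ polarize $B_D(\cM_3)$. By the claim, they lie in the component of $\omega+\zeta$. The closure of this cone therefore contains $y$, and Proposition \ref{prop:criterion} applies.
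\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
Let $\omega$ be ample in $\cM_2$, and consider the polynomial
\[
f(s)=(-1)^l\int_{\cM_2}Q(-s\omega).
\]
We have $(-1)^lQ(0)=\bigl(\prod_\beta(\tau+q_\beta)-\prod_\beta q_\beta\bigr)/\tau$. By \eqref{eq:phi} and \eqref{eq:residue},
\[
f(0)\prod_\beta\hgt(\beta)=\int_S\Res_\tau\frac{c(\tau\one+\eta+h)}{\tau}\left(1-\prod_\beta\frac{q_\beta}{\tau+q_\beta}\right)=\int_Sc(\eta+h).
\]
Here, the second term has no residue because $\deg c<N$. Since $\deg c=\dim S$, the right side is the coefficient of $\alpha_1^{m_1}\cdots\alpha_r^{m_r}$ in $c$. We must show that $f(0)\ge0$, and we follow the argument of \cite{BG}.

If $B_l(\cM_2)=0$, then $f=0$. Otherwise, $\int_{\cM_2}\omega^l>0$ by Proposition \ref{prop:quotient}, so $f(s)>0$ for large $s$. Suppose that $f(s)=0$ for some $s>0$, and let
\[
a=\frac{Q(\zeta)-Q(-s\omega)}{\zeta+s\omega}\in F'_{l-1}.
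\]
We have $\int_{\cM_3}a\,\omega^l=\int_{\cM_2}\omega^l>0$, so $a\ne0$ in $B_{2l-1}(\cM_3)$. On the other hand, $(\zeta+s\omega)a=-Q(-s\omega)$. The coefficient of $\zeta^{l-1}$ in an element of $F'_{l-1}$ is a scalar, so the pairing of $Q(-s\omega)$ with such an element is a multiple of $f(s)=0$. Thus $(\zeta+s\omega)a=0$ in $B_{2l-1}(\cM_3)$.

This contradicts the hard Lefschetz property of the ample class $\zeta+s\omega$, given by Proposition \ref{prop:bundle}. Hence $f>0$ on $(0,\infty)$, and $f(0)\ge0$.
\end{proof}

\subsection{Comparison with the general orbit}\label{sec:upper}

\begin{proposition}\label{prop:step}
Let $M\subset W$ be a Coxeter matroid, and let $M'=M\cup Ms_i$. Then $M'$ is a Coxeter matroid. If $x'$ is its function, then for every $u\in W$,
\[
\int_{X_W}\sigma_u\circ x'-\int_{X_W}\sigma_u\circ x\in\bZ_{\ge0}[\alpha_1,\ldots,\alpha_r].
\]
\end{proposition}

\begin{proof}
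The map $g\mapsto\min(g,gs_i)$ preserves Bruhat order. So $M'$ is a Coxeter matroid, with $x'(w)=x(w)s_i$ if $w^{-1}x(w)\alpha_i<0$, and $x'(w)=x(w)$ otherwise.

Let $\varpi_i$ be the fundamental weight, and let $\Delta\in H^1_T(X_W)$ be the class with $\Delta_w=x(w)\varpi_i-x'(w)\varpi_i$. In the two cases, $\Delta_w$ equals $x(w)\alpha_i$ and $0$, respectively. Therefore,
\[
\sigma_u\circ x'-\sigma_u\circ x=\Delta\cdot\bigl((\partial_i\sigma_u)\circ x\bigr).
\]
Moreover, each $\Delta_w$ is a non-negative integer combination of the tangent weights $-w\alpha_j$. Its coefficients are those of the toric divisors through $w$ in the expansion of $\Delta$. So $\Delta$ is a non-negative integer combination of classes of strata. Apply Theorem \ref{thm:strata} to each of these strata and to $\partial_i\sigma_u$, which is a Schubert class or zero.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:OG}]
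Theorem \ref{thm:strata}, applied to the preimage of $M$ in $W$, gives $[M]\succeq0$. Suppose that the polytope has dimension $r$. Applying Proposition \ref{prop:step} along a reduced word for $w_0$ enlarges the preimage of $M$ to all of $W$. Hence $[M]\preceq[W/W_P]$.

If $w\notin M$, then $[M]$ pairs to zero with the class of the fixed point $w$. The class $[W/W_P]$ does not, because $w$ is a fixed point of the general orbit closure, and a projective toric variety has non-zero equivariant multiplicity at each fixed point. This proves Theorem \ref{thm:main}. For $\OG(n,2n+1)$, the class $[W/W_P]$ is given by \eqref{eq:CL}, and Theorem \ref{thm:OG} follows.
\end{proof}

\appendix

\section{Generalities on the Hodge-Riemann relations}

\subsection{Hodge forms}

\begin{proof}[Proof of Lemma \ref{lem:hodge}]
For (a), let $f$ of degree at most $p<l$ be orthogonal to all polynomials of degree at most $p$. Then the remainder $g$ of $fe^z$ modulo $\prod(z-a_i)$ has degree at most $l-2-p$. The function $fe^z-g$ has $l$ real zeros, with multiplicity. By Rolle's theorem, its derivative of order $l-1-p$ has $p+1$ real zeros. This derivative is $e^z$ times a polynomial of the same degree as $f$, so $f=0$.

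The signatures therefore do not depend on the $a_i$, and we may take them all to be zero. The Gram matrix in degrees at most $p$ is then $\bigl(1/(l-1-i-j)!\bigr)_{0\le i,j\le p}$. Reversing its columns gives Aitken's determinant for standard tableaux of a $(p+1)\times(l-1-p)$ rectangle, which is positive. So the Gram determinant has sign $(-1)^{p(p+1)/2}$ for each $p$, which proves (a).

For (b), the Lefschetz decomposition splits $A$ orthogonally into strings $a,\omega a,\ldots,\omega^{d-2j}a$, with $a\in A^j$ and $(-1)^j\int a^2\omega^{d-2j}>0$. Apply (a) to each string, with $l=d-2j+1$ and all $a_i=0$.
\end{proof}

\subsection{Convexity}

The computation below is the curvature computation for Hodge bundles of Griffiths-Schmid \cite{GS}, specialized to our setting.

\begin{proof}[Proof of Lemma \ref{lem:convex}]
Polarizing is an open condition, invariant under positive scaling. Let $G_p(\omega)$ be the Gram determinant of $\langle a,b\rangle=\int ab\,e^\omega$ on $A^{\le p}$, in a fixed basis. Put $G=\prod_p|G_p|$.

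Suppose that $\omega$ polarizes $A$. By Lemma \ref{lem:hodge}(b), there is an orthogonal decomposition $A=\bigoplus_jU_j$, with $A^{\le p}=\bigoplus_{j\le p}U_j$ and with $U_j$ being $(-1)^j$-definite. Let $\pi$ be the orthogonal projection to $A^{\le p}$. Choose orthogonal bases of $U_0,\ldots,U_p$, and let $a$ run over their union. For $f\in A^1$, differentiating the determinant twice gives
\[
\frac{d^2}{ds^2}\log|G_p(\omega+sf)|\Big|_{s=0}
=\operatorname{tr}_{A^{\le p}}(\pi f^2-\pi f\pi f)
=\sum_a\frac{\langle(1-\pi)fa,(1-\pi)fa\rangle}{\langle a,a\rangle}.
\]
The vector $(1-\pi)fa$ vanishes unless $a\in U_p$, in which case it lies in $U_{p+1}$. So every term is at most zero. Hence $\log G$ is concave on any segment of polarizing classes.

If $a\in A^p$ and $\omega^{d-2p}a=0$, then $a$ is orthogonal to $A^{\le p}$. So $G(\omega)\ne0$ implies the hard Lefschetz property. By continuity of signatures, a limit of polarizing classes at which $G\ne0$ is polarizing.

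Now let $\omega_s$, for $0\le s\le1$, be a path of polarizing classes. Consider the set of $s$ for which the segment from $\omega_0$ to $\omega_s$ consists of polarizing classes. It is open and contains $0$. On each such segment, $G\ge\min(G(\omega_0),G(\omega_s))$, so the set is also closed. It therefore contains $1$.
\end{proof}

\end{document}
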